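\documentclass[12pt,a4paper]{amsart}
\usepackage[british]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,slashed}
\usepackage[centering]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\Dir}{\slashed{D}}
\newcommand{\Conf}{\mathscr{C}}
\newcommand{\Gau}{\mathscr{G}}
\newcommand{\Hs}{\mathscr{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\W}{\mathcal{W}}
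\newcommand{\Os}{\mathcal{O}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Bog}{\mathcal{B}}
\newcommand{\mc}{{\mu,\kappa}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rat}{Rat}

\title[Completeness of monopole moduli spaces]{Completeness and complex geometry of the moduli spaces of monopoles with arbitrary symmetry breaking}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the hyper-Kähler metric on the moduli space of framed monopoles over \(\RR^3\) is complete, for every simply connected compact gauge group and every mass and charge. The moduli space is non-empty exactly when its magnetic and holomorphic charges are non-negative. It is then biholomorphic to a space of based rational maps into the full flag manifold, with a holomorphic symplectic form given by a residue. On this fixed complex manifold the metric depends continuously on the mass, also where the symmetry breaking ceases to be maximal. This answers a question of Murray and Singer and proves a conjecture of Lee, Weinberg and Yi.\\
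\textit{Keywords}: Monopoles, hyper-Kähler metrics, completeness, rational maps
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and overview}

The moduli space of framed \(\mathrm{SU}(2)\)-monopoles of charge \(k\) is a connected, complete hyper-Kähler manifold, whose underlying complex manifold is the space of based rational maps of degree \(k\) \cite{Don84,Tau85,AH88,Nak93}. For larger groups the corresponding picture has only been partly established, especially when the centraliser of the mass is non-Abelian.

On the holomorphic side, a bijection between monopoles and based rational maps into flag manifolds was found by Hurtubise \cite{Hur89} for classical groups, and by Jarvis \cite{Jar98a,Jar98b} for all groups and all types of symmetry breaking. Braverman, Finkelberg and Nakajima \cite[Remark~1.1]{BFN19} point out that it is not clear whether these proofs give an isomorphism of complex manifolds. An algebraic symplectic form on the spaces of rational maps was constructed in \cite{FKMM99}.

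On the Riemannian side, particular metrics were studied through Nahm's equations and finite-dimensional quotients \cite{Dan93,GRG97}. Murray and Singer \cite{MS03} conjectured that the \(L^2\) metric is hyper-Kähler once the mass \(\mu\) and the charge \(\kappa\) are both fixed. Following work of Kottke \cite{Kot15} and Sánchez Galán \cite{San19}, this was proved by Mendizabal \cite{Men24}, whose theorem says that the moduli space \(\M_\mc\), if it is not empty, is a hyper-Kähler manifold of the predicted dimension. More recently, Cherkis and Stern \cite{CS25} showed that finite energy monopoles are asymptotically sums of Abelian ones, whatever the symmetry breaking. Monopoles with arbitrary symmetry breaking have also been constructed from Nahm data \cite{CN22}.

Murray and Singer raised three further problems \cite[\S\S3--4]{MS03}. They asked whether the metric is complete for all \(\mu\) and \(\kappa\). They conjectured that all charges allowed by the known inequalities occur. Finally, they formulated a conjecture of Lee, Weinberg and Yi \cite{LWY96}, according to which the metric for any mass is a limit of metrics for regular masses. To our knowledge these problems have remained open in general. We settle all three for the spaces \(\M_\mc\), together with the question about complex structures.

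As a bijection of sets, our correspondence with rational maps is a version of Jarvis's theorem, and we do not claim it as new. We prove it here because the framing of \cite{Men24} differs from his, and because we need a construction which is holomorphic in the rational map and uniform in the mass. Scattering along parallel lines goes back to \cite{Hur85,AH88,Jar98a}, and the description of rational maps by scattering matrices, with their multiplication, comes from \cite{BDG17,BFN19}. Our way of correcting an approximate solution, by Dirichlet problems and a barrier, follows \cite{Don92,Ban93,NR01}.

Section~\ref{sec-setup} collects the results of \cite{Men24} that we use. Section~\ref{sec-complete} proves completeness. Its main point is that the constant in the quadratic decay of the curvature obeys a linear Gronwall inequality along paths in the moduli space. Section~\ref{sec-scattering} relates monopoles to scattering matrices, and Section~\ref{sec-geometry} determines the complex structure, the symplectic form and the dependence on the mass. The conclusions are gathered in Theorem~\ref{thm-main}, which can be summarised as follows.

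\begin{theorem*}
Let \(G\) be a compact, connected, simply connected Lie group, and let \(\mu\) and \(\kappa\) lie in the Lie algebra \(\ft\) of a maximal torus, with \(\exp(2\pi\kappa)=1_G\). Choose positive roots \(R^+\) such that \(\mu\) belongs to
\begin{equation}\label{eq-cone}
\ft_\kappa=\{\nu\in\ft\mid i\alpha(\nu)\geq0\text{ for all }\alpha\in R^+,\text{ strictly if }i\alpha(\kappa)>0\}\,,
\end{equation}
and put \(k_j=iw_j(\kappa)\), where the \(w_j\) are the fundamental weights.

Then \(\M_\mc\) is non-empty if and only if all \(k_j\geq0\). In that case it is a connected, complete hyper-Kähler manifold, biholomorphic to the space of based rational maps of degree \((k_j)\) into the full flag manifold of \(G\). On that space, the holomorphic symplectic form is independent of \(\mu\), and the metric depends continuously on \(\mu\in\ft_\kappa\) in the \(C^\infty_{\mathrm{loc}}\) topology.
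\end{theorem*}

A suitable \(R^+\) always exists: take one for which \(i(\mu-\varepsilon\kappa)\) is dominant for small \(\varepsilon>0\). Thus no mass or charge is excluded.

\subsection{Notation}

We fix \(G\), the maximal torus \(T\), the charge \(\kappa\) and \(R^+\) as in the theorem, and always take \(\mu\in\ft_\kappa\). The opposite Borel subgroups of \(G^\CC\) are \(B_\pm=T^\CC N_\pm\). The invariant inner product on \(\g\) and its complex bilinear extension are both written \(\langle\cdot,\cdot\rangle\).

Let \(P\) be a principal \(G\)-bundle over \(\RR^3\). We choose a faithful unitary representation \(V\) of \(G\), with associated bundle \(E\). A \emph{frame} is a local section of \(P^\CC\), viewed as a family of isomorphisms from \(V\) to the fibres of \(E\). For frames \(e\) and \(e'\), therefore, \(e'e^{-1}\) is a complex gauge transformation and \(e^{-1}e'\) is a \(G^\CC\)-valued function.

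In any oriented orthonormal coordinates on \(\RR^3\) we write
\[
z=x_1+ix_2\,,\qquad t=x_3\,,\qquad r=|x|\,,\qquad\rho=(1+r^2)^{1/2}\,.
\]
The ball with centre \(x\) and radius \(\lambda\) is \(\BB(x,\lambda)\), and \(\Delta=\sum_j\partial_j^2\).

\section{Framed monopoles}\label{sec-setup}

We recall the construction of the moduli space and then rewrite the Bogomolny equation in complex terms.

\subsection{The model and the function spaces}

A \emph{pair} \(M=(A,\Phi)\) consists of a connection on \(P\) and a section of \(\Ad(P)\). The Bogomolny equation is
\[
\Bog(M):=\star F_A-\dd_A\Phi=0\,.
\]
We regard \(M\) as an \(x_0\)-invariant connection on \(\RR^4\). Its covariant derivative \(\nabla_M\) has the three components \(\nabla_1,\nabla_2,\nabla_3\) of \(\nabla_A\) and a fourth one, \(\nabla_0=\ad_\Phi\). The Bogomolny equation is then the anti-self-duality equation. On sections of \(\Ad(P)\) we write \(\dd_M=(\dd_A,\ad_\Phi)\). The operator \(\Dir_M\) combines the linearisation of \(\Bog\) with \(\dd_M^*\), so it is the elliptic operator \(\dd^+\oplus\dd^*\) of the connection on \(\RR^4\).

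Let \(Q\) be the radial extension of the \(T\)-bundle with connection over \(S^2\) whose curvature is \(\frac12\kappa\,\mathrm{dvol}\). The \emph{model} \(M_\mc\) is a smooth pair which, for \(r\geq1\), is induced from \(Q\) and has Higgs field \(\mu-\kappa/2r\). Its extension over the unit ball does not affect the moduli space. We take the connection independent of \(\mu\) and the Higgs field affine in \(\mu\). We abbreviate \(\nabla_{M_\mc}\) to \(\nabla\), and denote its three-dimensional part by \(\nabla'\).

Near infinity a section \(u\) splits as \(u_C+u_\perp\) along \(\ker\ad_\mu\) and its orthogonal complement. For \(s\geq1\) and \(k\in\{0,1,2\}\), the space \(\Hs^{s,k}\) of \cite{Men24} consists of the sections of \((\bigwedge^1\oplus\bigwedge^0)\otimes\Ad(P)\) which are locally in \(H^{s+k}\) and for which
\begin{equation}\label{eq-norm}
\sum_{j\leq s+k}\|\rho^{1-k+j}(\nabla')^ju_C\|_{L^2}+\sum_{j\leq s,\ l\leq k}\|\rho^{1+j}(\nabla')^{j+l}u_\perp\|_{L^2}
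\end{equation}
is finite near infinity. The same conditions define spaces \(\Hs^{s,k}_j\) of \(\Ad(P)\)-valued \(j\)-forms, and spaces of sections of \(\End(E)\). The Sobolev inequality on dyadic annuli gives
\begin{equation}\label{eq-sobolev}
|(\nabla')^ju|\leq C\rho^{k-5/2-j}\|u\|_{\Hs^{s,k}}\,,\qquad j\leq s+k-2\,.
\end{equation}

\begin{definition}
A smooth section \(u\) belongs to \(\Os^\delta\) if \(|\nabla^ju|\leq C_j\rho^{-\delta-j}\) for all \(j\geq0\). A family of sections, in which \(\mu\) may vary, is \emph{bounded in \(\Os^\delta\)} if the \(C_j\) can be chosen uniformly.
\end{definition}

Near infinity \(\nabla_0\) has a bounded inverse on the second summand, so there
\begin{equation}\label{eq-perp}
|(\nabla')^ju_\perp|\leq C|\nabla^{j+l}u|\qquad\text{for all }j,l\geq0\,,
\end{equation}
with \(C\) depending on \(\mu\) and \(l\). Hence \(\Os^\delta\subset\Hs^{s,k}\) whenever \(\delta>\frac52-k\).

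\subsection{The hyper-Kähler structure}

Let \(\Conf^s=M_\mc+\Hs^{s,1}\), and let \(\Gau^s\) be the group of gauge transformations \(\gamma\) of \(P\) with \(\gamma-1\in\Hs^{s,2}\). By a \emph{monopole} we mean a zero of \(\Bog\) in \(\Conf^s\). The moduli space \(\M_\mc\) is the set of monopoles modulo \(\Gau^s\). The following facts are proved in \cite[\S\S3.6, 3.7 and 5]{Men24}; part (b) is established in the proof of the first proposition of \S5.1 there.

\begin{theorem}[Mendizabal]\label{thm-men}
Let \(s\geq1\) and \(M\in\Conf^s\).
\begin{enumerate}
\item[(a)] Compactly supported smooth sections are dense in the above spaces. The bracket \(\Hs^{s,2}_0\times\Hs^{s,1}\to\Hs^{s,1}\) and the map \(\dd_M\colon\Hs^{s,2}_0\to\Hs^{s,1}\) are continuous, and one may integrate by parts between \(\Hs^{s,2}_0\) and \(\Hs^{s,1}\). The group \(\Gau^s\) is a Banach Lie group with Lie algebra \(\Hs^{s,2}_0\). It acts smoothly on \(\Conf^s\), with infinitesimal action \(-\dd_M\). The map \(\Bog\colon\Conf^s\to\Hs^{s,0}_1\) is smooth.
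\item[(b)] The operator \(\dd_M^*\dd_M\colon\Hs^{s,2}_0\to\Hs^{s,0}_0\) is an isomorphism.
\item[(c)] Every monopole is \(\Gau^s\)-equivalent to one in \(M_\mc+\Os^2\).
\item[(d)] If non-empty, \(\M_\mc\) is a manifold of dimension \(4\sum_jk_j\), independent of \(s\). The monopoles form a submanifold of \(\Conf^s\) which submerses onto it, and the tangent space at \([M]\) is \(\ker\Dir_M\subset\Hs^{s,1}\). The \(L^2\) metric and the quaternionic structure of \(\Hs^{s,1}\) restrict to a hyper-Kähler structure on \(\M_\mc\).
\end{enumerate}
\end{theorem}

From now on \(s=10\) unless stated otherwise. By \eqref{eq-sobolev}, this provides all the classical derivatives that we need.

\subsection{Complex gauge transformations}

To a pair we attach the operators
\[
\D_1=\nabla_1+i\nabla_2\,,\qquad\D_2=\nabla_3-i\Phi
\]
on \(E\) and its associated bundles. On functions they are \(2\partial_{\bar z}\) and \(\partial_t\). They are the Cauchy--Riemann operators for the complex coordinates \(z\) and \(t-ix_0\) on \(\RR^4\), and \([\D_1,\D_2]=i(\Bog_1+i\Bog_2)\). We call the pair \emph{integrable} if this commutator vanishes. The remaining equation \(\Bog_3=0\) is the Hermitian Yang--Mills equation. A frame annihilated by \(\D_1\) and \(\D_2\) is called \emph{holomorphic}. The operators of the model are denoted by \(\D_j^0\).

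Adding \(v=(a,\varphi)\) to a pair adds \(v_1=a_1+ia_2\) to \(\D_1\) and \(v_2=a_3-i\varphi\) to \(\D_2\). Multiplication of \((v_1,v_2)\) by \(i\) is the complex structure \(I\) associated with the \(t\)-axis. The other two Kähler forms combine into
\begin{equation}\label{eq-omega}
\omega_\CC(v,v')=(\omega_1+i\omega_2)(v,v')=-i\int_{\RR^3}\langle v_1,v_2'\rangle-\langle v_2,v_1'\rangle\,.
\end{equation}

A complex gauge transformation \(\gamma\) acts on pairs by \(\D_j\mapsto\gamma\D_j\gamma^{-1}\). This action is complex affine and preserves integrability. Expanding in powers of \(\ad_\xi\) and using Theorem~\ref{thm-men}(a), we see that \((\xi,M)\mapsto e^{i\xi}\cdot M\) is a smooth map \(\Hs^{s,2}_0\times\Conf^s\to\Conf^s\).

The next lemma is standard. It holds for any compact structure group with an invariant inner product.

\begin{lemma}\label{lem-kato}
Let \(\xi\) be a section of \(\Ad(P)\) and \(M_\tau=e^{i\tau\xi}\cdot M\). Then
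\begin{equation}\label{eq-variation}
\partial_\tau M_\tau=-I\dd_{M_\tau}\xi\,,\qquad\partial_\tau\Bog_3(M_\tau)=\dd_{M_\tau}^*\dd_{M_\tau}\xi\,,
\end{equation}
and, where \(\xi\neq0\),
\begin{equation}\label{eq-kato}
|\xi|\,\Delta|\xi|\geq\langle\Bog_3(M)-\Bog_3(e^{i\xi}\cdot M),\xi\rangle\,.
\end{equation}
Consequently, a complex gauge transformation which tends to \(1\) at infinity and takes a monopole to a monopole is unitary.
\end{lemma}
\begin{proof}
We have \(\partial_\tau\D_j=-i\D_j\xi\), which is the first formula. In components it reads \((a_1,a_2,a_3,\varphi)=(\nabla_2\xi,-\nabla_1\xi,-\nabla_0\xi,\nabla_3\xi)\). Inserting this into
\[
\dd\Bog_3(a,\varphi)=\nabla_1a_2-\nabla_2a_1+\nabla_0a_3-\nabla_3\varphi
\]
gives the second. Kato's inequality yields \(|\xi|\Delta|\xi|\geq-\langle\dd_{M_\tau}^*\dd_{M_\tau}\xi,\xi\rangle\) for each \(\tau\), and integration over \([0,1]\) gives \eqref{eq-kato}.

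For the last claim, write the transformation as \(\gamma_0e^{i\xi}\) with \(\gamma_0\) unitary. Then \(|\xi|\) is subharmonic and tends to zero, so it vanishes.
\end{proof}

\section{Completeness}\label{sec-complete}

We show that the horizontal lift of a path of finite length has finite length for the Banach norm of the configuration space.

\subsection{Local estimates}

Working on \(\RR^4\) gives estimates which do not involve the size of the Higgs field.

\begin{lemma}\label{lem-local}
For each \(\Theta>0\) and \(j\geq0\) there is a constant \(C\) with the following property. If \(M\) is a smooth solution of the Bogomolny equation on \(\BB=\BB(x,\lambda)\) with \(\lambda\int_\BB|F_A|^2\leq\Theta\), and \(\Dir_Mv=0\) on \(\BB\), then
\[
|F_A(x)|\leq C\lambda^{-2}\,,\qquad|\nabla_M^jv(x)|\leq C\lambda^{-3/2-j}\|v\|_{L^2(\BB)}\,.
\]
\end{lemma}
\begin{proof}
By scaling we may take \(\lambda=1\). On a four-dimensional ball of radius \(\varepsilon\leq1\) centred over \(x\), the anti-self-dual connection has energy at most \(C\varepsilon\Theta\). Choose \(\varepsilon=\varepsilon(\Theta)\) so that this is below Uhlenbeck's constant. By \cite[Theorems~2.3.7 and~2.3.8]{DK90}, there is a gauge in which the connection form and all its derivatives are bounded in terms of \(\Theta\) on the ball of radius \(\varepsilon/2\). This gives the first inequality. The second is the interior elliptic estimate for \(\dd^+\oplus\dd^*\) in that gauge.
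\end{proof}

By gauge invariance and Theorem~\ref{thm-men}(c), the lemma applies with \(j\leq3\) to all monopoles in \(\Conf^{10}\).

\begin{lemma}\label{lem-bounded}
There is a number \(\lambda_0>0\), depending only on \(G\) and \(|\mu|\), such that every monopole satisfies \(|F_A|\leq\lambda_0^{-2}\).
\end{lemma}
\begin{proof}
The Bogomolny equation and the Bianchi identity give \(\Delta|\Phi|^2=2|F_A|^2\). Hence \(|\Phi|\leq|\mu|\) by the maximum principle. Integrating the same identity against a cutoff function gives \(\int_{\BB(x,1)}|F_A|^2\leq C|\mu|^2\), and Lemma~\ref{lem-local} applies.
\end{proof}

\subsection{Paths of finite length}

\begin{proposition}\label{pro-complete}
The \(L^2\) metric on \(\M_\mc\) is complete.
\end{proposition}
\begin{proof}
It suffices to show that a smooth path of unit speed, defined on a bounded interval \([0,\tau_1)\), has a limit at \(\tau_1\).

Using local sections, lift it to a piecewise smooth path of monopoles \(M'_\tau\in\Conf^{10}\) starting in \(M_\mc+\Os^2\). Put
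\[
\xi_\tau=(\dd_{M'_\tau}^*\dd_{M'_\tau})^{-1}\dd_{M'_\tau}^*\partial_\tau M'_\tau\,,
\]
and solve \(\partial_\tau\gamma_\tau=\gamma_\tau\xi_\tau\), \(\gamma_0=1\), in \(\Gau^{10}\). The lift \(M_\tau=\gamma_\tau\cdot M'_\tau=(A_\tau,\Phi_\tau)\) has velocity \(v_\tau=\Ad_{\gamma_\tau}(\partial_\tau M'_\tau-\dd_{M'_\tau}\xi_\tau)\), so
\[
\Dir_{M_\tau}v_\tau=0\,,\qquad\|v_\tau\|_{L^2}=1\,.
\]
All constants below are independent of \(\tau\).

We first bound the function
\[
K(\tau)=1+\sup\rho^2|F_{A_\tau}|\,,
\]
which is finite and continuous by \eqref{eq-sobolev}. Given \(x\) and \(\tau\), let
\[
\lambda=\max\Bigl\{\lambda_0,\frac{\rho(x)}{2\sqrt{K(\tau)}}\Bigr\}\,.
\]
Then \(|F_{A_\tau}|\leq\lambda^{-2}\) on \(\BB(x,\lambda)\). If \(\lambda=\lambda_0\) this is Lemma~\ref{lem-bounded}. Otherwise it holds because \(\rho\geq\rho(x)/2\) on the ball. Thus Lemma~\ref{lem-local} applies with \(\Theta=4\pi/3\), and gives
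\[
|\partial_\tau F_{A_\tau}(x)|\leq C|\nabla_{M_\tau}v_\tau(x)|\leq C'\lambda^{-5/2}\leq4C'\lambda_0^{-1/2}K(\tau)\rho(x)^{-2}\,.
\]
Therefore \(K(\tau)\leq K(0)+C\int_0^\tau K\), and \(K\) is bounded on \([0,\tau_1)\) by Gronwall's inequality.

We may now apply Lemma~\ref{lem-local} on the balls \(\BB(x,\rho(x)/2)\) with a uniform \(\Theta\). For \(j\leq3\) we obtain
\begin{equation}\label{eq-moving}
\rho^j|\nabla_{M_\tau}^jv_\tau|\leq Cf_\tau\,,\qquad f_\tau(x):=\rho(x)^{-3/2}\|v_\tau\|_{L^2(\BB(x,\rho(x)/2))}\,.
\end{equation}
Here \(f_\tau\leq\rho^{-3/2}\), and \(\|f_\tau\|_{L^2}\leq C\) by Fubini's theorem.

We claim that the same bound holds for the derivatives defined by the model:
\begin{equation}\label{eq-fixed}
\rho^j|\nabla^jv_\tau|\leq Cf_\tau\,,\qquad j\leq3\,.
\end{equation}
For \(j=0\) this is \eqref{eq-moving}. Suppose that it is known for orders \(l<j\). Since \(m_\tau=M_\tau-M_\mc\) equals \(m_0+\int_0^\tau v\), with \(m_0\in\Os^2\), we have \(|\nabla^lm_\tau|\leq C\rho^{-3/2-l}\) for \(l<j\). The difference \(\nabla_{M_\tau}^jv_\tau-\nabla^jv_\tau\) is a sum of products
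\[
\nabla^{l_1}m_\tau\cdots\nabla^{l_q}m_\tau\,\nabla^lv_\tau\,,\qquad q\geq1\,,\quad l+\sum_a(l_a+1)=j\,.
\]
Each is bounded by \(C\rho^{-j}f_\tau\), which proves the claim.

By \eqref{eq-norm}, \eqref{eq-perp} with \(l=1\), and \eqref{eq-fixed}, the norms \(\|v_\tau\|_{\Hs^{1,1}}\) are bounded. Hence \(M_\tau\) converges in \(\Conf^1\) as \(\tau\to\tau_1\). The limit is a monopole because \(\Bog\) is continuous. As the manifold \(\M_\mc\) does not depend on \(s\), the path converges in it.
\end{proof}

\section{Scattering matrices}\label{sec-scattering}

We describe rational maps by polynomial matrices and associate such a matrix with every integrable pair. We then reconstruct a monopole from its matrix, keeping track of the parameters.

\subsection{Matrices and rational maps}

For a complex Lie group \(H\), let \(H_1\) be the group of germs of holomorphic maps \((\PP^1,\infty)\to(H,1)\).

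We will repeatedly use \emph{Laurent splitting}. If \(H\) is unipotent, a holomorphic map \(\{|z|>r_0\}\to H\) is uniquely the product, in either prescribed order, of an element of \(H_1\) and an entire map. The factors depend holomorphically on parameters. For Abelian \(H\) this is the Laurent expansion, and the general case follows by induction along the central series. Taking logarithms gives the same statement for null-homotopic maps into \(T^\CC\).

Note that \(z^{-i\kappa}=\exp(-i\kappa\log z)\) is single valued.

\begin{definition}
The space \(\W_\kappa\) of \emph{scattering matrices} consists of the entire maps \(S\colon\CC\to G^\CC\) which near infinity have the form
\begin{equation}\label{eq-gauss}
S=b\,z^{-i\kappa}n\,,\qquad b\in(B_+)_1\,,\quad n\in(N_-)_1\,.
\end{equation}
\end{definition}

Such a map is polynomial, and it determines \(b\) and \(n\).

Let \(y_j\) be a lowest weight vector, of weight \(-w_j\), in an irreducible representation of \(G^\CC\). Let \(\Rat_\kappa\) be the space of holomorphic maps \(f\colon\PP^1\to G^\CC/B_-\) with \(f(\infty)=B_-\) whose composition with \(gB_-\mapsto[gy_j]\) has degree \(k_j\) for each \(j\). When non-empty, it is a complex manifold of dimension \(2\sum_jk_j\) \cite{FKMM99}. It is also connected, because the space of unbased maps of a given degree is connected \cite{Tho98} and fibres over the simply connected flag manifold with fibre \(\Rat_\kappa\).

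The following is essentially known \cite[\S2]{BFN19}. We include a proof of the form that we need.

\begin{lemma}\label{lem-matrices}
\leavevmode
\begin{enumerate}
\item[(a)] The map \(S\mapsto SB_-\) is a bijection \(\W_\kappa\to\Rat_\kappa\). We use it to make \(\W_\kappa\) a complex manifold.
\item[(b)] Locally on \(\W_\kappa\) there is an \(r_0>1\) such that \(b=\exp X_+\) and \(n=\exp X_-\) for \(|z|>r_0\), where \(X_\pm\) are bounded holomorphic functions of \((S,z)\) which vanish at \(z=\infty\).
\item[(c)] The space \(\W_\kappa\) is non-empty if and only if all \(k_j\geq0\).
\end{enumerate}
\end{lemma}
\begin{proof}
If \(S\in\W_\kappa\), then \(Sy_j=z^{k_j}by_j\) is a nowhere vanishing polynomial vector of degree \(k_j\). So \(k_j\geq0\) and \(SB_-\in\Rat_\kappa\).

Conversely, consider the maps \(f\) in a small polydisc of \(\Rat_\kappa\). They lift to a holomorphic family of entire maps \(\tilde S\) into \(G^\CC\), since holomorphic \(B_-\)-bundles over the product of a polydisc and \(\CC\) are trivial. For \(|z|\) large, uniformly in \(f\), we can write \(\tilde S=n_+\tilde h\tilde n\) with factors in \(N_+\), \(T^\CC\) and \(N_-\), and with \(n_+\in(N_+)_1\). The condition on degrees says that \(\tilde hz^{i\kappa}\) is null-homotopic. By Laurent splitting, there is a unique entire \(T^\CC\)-valued map, and then a unique entire \(N_-\)-valued map, by which we can multiply \(\tilde S\) on the right to obtain the form \eqref{eq-gauss}. Every step is holomorphic in \(f\). This proves (a) and (b).

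For (c) it remains to construct elements. We have \(1\in\W_0\). When \(i\kappa\) is a simple coroot, we apply the corresponding homomorphism \(\mathrm{SL}(2,\CC)\to G^\CC\) to
\[
\begin{pmatrix}0&1\\-1&z\end{pmatrix}=\begin{pmatrix}1&z^{-1}\\0&1\end{pmatrix}\begin{pmatrix}z^{-1}&0\\0&z\end{pmatrix}\begin{pmatrix}1&0\\-z^{-1}&1\end{pmatrix}.
\]
Given \(S=bz^{-i\kappa}n\in\W_\kappa\) and \(S'=b'z^{-i\kappa'}n'\in\W_{\kappa'}\), write \(nb'=b''n''\) with \(b''\in(B_+)_1\) and \(n''\in(N_-)_1\). Then
\[
SS'=(bz^{-i\kappa}b''z^{i\kappa})\,z^{-i(\kappa+\kappa')}\,(z^{i\kappa'}n''z^{-i\kappa'}n')\,.
\]
The first factor lies in \(B_+\), with torus part in \((T^\CC)_1\), and the last lies in \(N_-\). Multiplying on the left and right by suitable entire maps into \(N_+\) and \(N_-\), we obtain an element of \(\W_{\kappa+\kappa'}\). Since the \(k_j\) are the coefficients of \(i\kappa\) in the simple coroots, (c) follows.
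\end{proof}

\subsection{From pairs to matrices}

On the complement of the negative, respectively positive, \(t\)-axis, the bundle \(Q\) has sections \(f_\pm\) in which its connection form is
\[
\tfrac12\kappa\,(\pm1-t/r)\,\dd\arg z\,,
\]
and such that \(f_+=f_-(z/|z|)^{-i\kappa}\). For \(r>1\), put
\begin{equation}\label{eq-model-frames}
e_\pm=f_\pm\,e^{it\mu}(r\pm t)^{\mp i\kappa/2}\,.
\end{equation}
Using \(\partial_t\log(r\pm t)=\pm1/r\) and \((r+t)(r-t)=|z|^2\), one checks that these frames are holomorphic for the model, and that
\[
e_+=e_-z^{-i\kappa}\,.
\]

Let \(L\subset G^\CC\) be the common centraliser of \(\mu\) and \(\kappa\). Write \(\g^\CC=\fu_+\oplus\fl\oplus\fu_-\), where \(\fu_\pm\) are the sums of the remaining positive and negative root spaces, and let \(U_\pm=\exp\fu_\pm\). Set \(\Lambda=i\mu-i\kappa/2r\). Since \(\mu\in\ft_\kappa\), for large \(r\) we have
\begin{equation}\label{eq-dichotomy}
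\alpha(\Lambda)\geq\frac1{2r}\qquad\text{for every root }\alpha\text{ of }\fu_+\,.
\end{equation}
Consequently, along a vertical line, conjugation by either frame \eqref{eq-model-frames} makes a non-zero element of \(\fu_\pm\) tend to infinity as \(t\to\pm\infty\) and to zero as \(t\to\mp\infty\). It preserves norms on \(\fl\).

\begin{definition}
Let \(M\in\Conf^s\) be integrable and let \(\Omega\subset\CC\) be open. An \emph{upper frame} over \(\Omega\) is a holomorphic \(C^1\) frame \(\psi_+\) on \(\Omega\times\RR\) such that \(\psi_+e_+^{-1}\to1\) as \(t\to+\infty\), locally uniformly in \(z\). A \emph{lower frame} \(\psi_-\) is defined in the same way using \(e_-\) and \(t\to-\infty\).
\end{definition}

Two upper frames differ by a holomorphic function \(u(z)\) with \(e_+ue_+^{-1}\to1\). Such a \(u\) is unipotent, and its logarithm lies in \(\fu_-\). Thus upper frames are unique precisely up to holomorphic maps into \(U_-\). Likewise, lower frames are unique up to holomorphic maps into \(U_+\).

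\begin{lemma}\label{lem-frames}
An integrable pair \(M\in\Conf^s\) has upper and lower frames over \(\CC\). Moreover, for some \(r_1\) there are an upper frame \(\tilde\psi\) over \(\{|z|>r_1\}\) and an \(\ell\in L_1\) such that \(\tilde\psi\ell^{-1}z^{i\kappa}\) is a lower frame and
\begin{equation}\label{eq-uniform}
\tilde\psi e_+^{-1}=1+O(|z|^{-1/2})\qquad\text{uniformly in }t\in\RR\,.
\end{equation}
\end{lemma}
\begin{proof}
We use Levinson's method of asymptotic integration. Write \(\D_j=\D_j^0+p_j\). By \eqref{eq-sobolev}, the \(p_j\) and their first three derivatives are \(O(\rho^{-3/2})\). We work in the trivialisation \(f_+\) on \(\Omega\times J\), in two cases:
\begin{enumerate}
\item[(A)] \(\Omega\) is any disc and \(J=[t_0,\infty)\), with \(t_0\) large;
\item[(B)] \(\Omega=\{|z|>r_1\}\), with \(r_1\) large, and \(J=\RR\); here we put \(t_0=-\infty\).
\end{enumerate}
In both cases \eqref{eq-dichotomy} holds, the connection form of the model is bounded with its derivatives, and \(\|p_2(z,\cdot)\|_{L^1(J)}\) is small. In case (B) this norm is \(O(|z|^{-1/2})\).

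Let \(\mathcal X\) be the space of continuous maps \(J\to\g^\CC\) which tend to zero at \(+\infty\) and, in case (B), to an element of \(\fl\) at \(-\infty\), with the supremum norm. A right inverse of \(\partial_t-\ad_\Lambda\) is
\[
(\mathcal K_zY)(t)=\int_{t_0}^te^{\int_\tau^t\ad_\Lambda}\,Y_{\fu_-}(\tau)\,\dd\tau-\int_t^\infty e^{\int_\tau^t\ad_\Lambda}\,Y_{\fl\oplus\fu_+}(\tau)\,\dd\tau\,.
\]
By \eqref{eq-dichotomy} both kernels have norm at most \(1\), and dominated convergence shows that \(\mathcal K_z\) maps \(L^1(J)\) into \(\mathcal X\). The derivatives of \(1/r\) of positive order in \(x_1,x_2\) are integrable over \(J\), so \(\mathcal K_z\) depends smoothly on \(z\) in the operator norm.

The frame \(\tilde\psi=e^Xe_+\) satisfies \(\D_2\tilde\psi=0\) provided that
\[
X=-\mathcal K_z\Bigl(\frac{\ad_X}{e^{\ad_X}-1}\,p_2\Bigr)\,.
\]
The contraction principle gives a unique small solution \(X\in\mathcal X\), with \(\|X\|\leq C\|p_2\|_{L^1(J)}\). It is a \(C^2\) function of \(z\) with values in \(\mathcal X\). In case (A) we extend \(\tilde\psi\) to all \(t\) by solving \(\D_2\tilde\psi=0\).

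By integrability, \(\theta=\tilde\psi^{-1}\D_1\tilde\psi\) is independent of \(t\). On \(\Omega\times J\) we have
\begin{equation}\label{eq-theta}
e_+\theta e_+^{-1}=e^{-X}\bigl(\D_1^0e^X+p_1e^X\bigr)\,.
\end{equation}
For each \(z\) the right-hand side is bounded on \(J\) and tends to zero at \(+\infty\). Therefore \(\theta\in\fu_-\) in case (A), and \(\theta=0\) in case (B).

In case (A), we solve \(2\partial_{\bar z}u+\theta u=0\) on a smaller disc with \(u\) valued in \(U_-\), by successive scalar \(\bar\partial\)-equations along the central series. Then \(\tilde\psi u\) is an upper frame. Upper frames thus exist locally, and they are the holomorphic sections of a principal \(U_-\)-bundle over \(\CC\). This bundle is trivial, so there is a global upper frame. The argument for lower frames is symmetric.

In case (B), \(\tilde\psi\) is itself an upper frame and satisfies \eqref{eq-uniform}. Let \(\ell(z)\in L\) be the limit of \(e^X\) as \(t\to-\infty\). It commutes with \(\kappa\), so passing to this limit in \eqref{eq-theta} gives \(\partial_{\bar z}\ell=0\). By \eqref{eq-uniform}, \(\ell\in L_1\). Finally,
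\[
\tilde\psi\ell^{-1}z^{i\kappa}e_-^{-1}=e^Xe_+\ell^{-1}e_+^{-1}\to1\qquad\text{as }t\to-\infty\,.\qedhere
\]
\end{proof}

\begin{proposition}\label{pro-scattering}
For every integrable \(M\in\Conf^s\) there are unique upper and lower frames \(\psi_\pm\) over \(\CC\) such that
\[
\sigma_\mu(M):=\psi_-^{-1}\psi_+
\]
belongs to \(\W_\kappa\). This matrix is unchanged by complex gauge transformations which tend to \(1\) at infinity. The induced map \(\sigma_\mu\colon\M_\mc\to\W_\kappa\) is injective.
\end{proposition}
\begin{proof}
Start with any global upper and lower frames. For \(|z|>r_1\) we have \(\psi_+=\tilde\psi u_-\) and \(\psi_-u_+=\tilde\psi\ell^{-1}z^{i\kappa}\), with \(u_\pm\) holomorphic and valued in \(U_\pm\). Hence
\begin{equation}\label{eq-parabolic}
\psi_-^{-1}\psi_+=u_+\,z^{-i\kappa}\ell\,u_-\,.
\end{equation}
Since \(z^{-i\kappa}\) is central in \(L\), the Gauss decomposition in \(L\) shows that
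\[
(B_+)_1\,z^{-i\kappa}\,(N_-)_1=(U_+)_1\,z^{-i\kappa}L_1\,(U_-)_1\,.
\]
Also, multiplication \(U_+\times L\times U_-\to G^\CC\) is injective. So \eqref{eq-parabolic} lies in \(\W_\kappa\) if and only if \(u_\pm\in(U_\pm)_1\). By Laurent splitting, this holds for exactly one choice of \(\psi_\pm\). The invariance follows because such a transformation carries upper and lower frames to upper and lower frames.

Now let \(M=M_\mc+m\) and \(M'=M_\mc+m'\) be monopoles with the same matrix. We may assume that \(m,m'\in\Os^2\). The complex gauge transformation
\[
\gamma=\psi_+'\psi_+^{-1}=\psi_-'\psi_-^{-1}
\]
takes \(M\) to \(M'\), and is smooth by elliptic regularity. It tends to \(1\) as \(t\to\pm\infty\), uniformly for bounded \(z\). For large \(|z|\), the factors \(u_-\) in \eqref{eq-parabolic} agree for the two monopoles, so \(\gamma=\tilde\psi'\tilde\psi^{-1}=1+O(|z|^{-1/2})\) uniformly in \(t\). Thus \(\gamma\to1\) at infinity, and \(\gamma\) is unitary by Lemma~\ref{lem-kato}.

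Lastly, \(\nabla\gamma=\gamma m-m'\gamma\). Radial integration gives \(\gamma-1=O(\rho^{-1})\), and repeated differentiation gives \(\gamma-1\in\Os^1\). Therefore \(\gamma\in\Gau^s\).
\end{proof}

\subsection{From matrices to monopoles}

We first construct an approximate solution by cutting off the two factors of \eqref{eq-gauss} in the hemispheres where they are small.

\begin{lemma}\label{lem-approximate}
Every point of \(\ft_\kappa\times\W_\kappa\) has a neighbourhood \(\mathcal U\) over which there is a family of smooth integrable pairs \(M_{\mu,S}\) with the following properties.
\begin{enumerate}
\item[(a)] The differences \(M_{\mu,S}-M_\mc\) and their first derivatives in \(S\) are bounded in \(\Os^2\), and depend continuously on \((\mu,S)\) in \(C^\infty_{\mathrm{loc}}\).
\item[(b)] For fixed \(\mu\), the map \(S\mapsto M_{\mu,S}\) into \((\Conf^s,I)\) is holomorphic.
\item[(c)] We have \(\sigma_\mu(M_{\mu,S})=S\).
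\end{enumerate}
\end{lemma}
\begin{proof}
Take \(r_0\) and \(X_\pm\) from Lemma~\ref{lem-matrices}(b). Let \(\chi\) be a smooth function of \(t/r\) which is supported in \(|t/r|<\frac12\) and equals \(1\) for \(|t/r|\leq\frac14\). For \(r\geq2r_0\), define
\begin{equation}\label{eq-psi}
\psi=\begin{cases}
e_+\,,&\frac12\leq t/r\,,\\
e_+\exp(\chi X_-)\,,&0\leq t/r\leq\frac12\,,\\
e_-\exp((1-\chi)X_+)\,z^{-i\kappa}n\,,&-\frac12\leq t/r\leq0\,,\\
e_-S\,,&t/r\leq-\frac12\,.
\end{cases}
\end{equation}
In the two middle regions \(|z|\geq\frac{\sqrt3}2r\geq\sqrt3r_0\), and the four expressions fit together to a smooth frame.

At the given parameter value, this frame extends to a frame \(\psi_0\) on \(\RR^3\), because \(\pi_2(G^\CC)=0\). For nearby parameters we use \(\psi_0\exp(\chi_0\log(\psi_0^{-1}\psi))\) on \(r\leq3r_0\), where \(\chi_0\) is a cutoff function which vanishes near \(\{r\leq2r_0\}\) and equals \(1\) near \(r=3r_0\). We obtain global frames, still called \(\psi\), which are given by \eqref{eq-psi} for \(r\geq3r_0\). They are smooth in \(\mu\) and holomorphic in \(S\).

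Let \(M_{\mu,S}\) be the unique pair for which \(\psi\) is holomorphic. It is integrable, and its operators are \(\D_j^0+p_j\) with \(p_j=-(\D_j^0\psi)\psi^{-1}\). For \(r\geq3r_0\), the \(p_j\) vanish except in the two regions \(\frac14\leq\pm t/r\leq\frac12\), where
\begin{equation}\label{eq-p}
p_j=\mp(\D_j^0\chi)\,e_\pm X_\mp e_\pm^{-1}\,.
\end{equation}
Both \(\D_j^0\chi\) and \(X_\mp\) are \(O(r^{-1})\) there, and each derivative gains a factor \(r^{-1}\). In the trivialisation \(f_\pm\), the conjugation multiplies the component of weight \(\mp\alpha\), for \(\alpha\in R^+\cup\{0\}\), by
\[
e^{-c|t|}(r+|t|)^{d/2}\,,\qquad c=i\alpha(\mu)\geq0\,,\quad d=i\alpha(\kappa)\,.
\]
Each application of \(\nabla\) to this component, including \(\nabla_0\), contributes a factor \(O(c+r^{-1})\). Its \(l\)-th derivative is therefore bounded by
\[
C_l\,r^{-2-l}\,(1+cr)^le^{-cr/4}r^{d/2}\,.
\]
If \(d\leq0\), the last three factors have a bounded product, uniformly in \(c\geq0\). If \(d>0\), then \eqref{eq-cone} shows that \(c\) is bounded away from zero on a small \(\mathcal U\), and the product is again bounded.

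Since \eqref{eq-p} is linear in \(X_\pm\), these estimates give (a) and (b). Finally, \(\psi\) is an upper frame and \(\psi S^{-1}\) is a lower frame, which gives (c).
\end{proof}

To correct these pairs we use two published results.
\begin{enumerate}
\item[(D)] On a holomorphic vector bundle over a compact connected Kähler manifold with non-empty boundary, every Hermitian metric over the boundary extends uniquely to a Hermitian metric whose curvature has zero contraction with the Kähler form \cite[Theorem~1]{Don92}.
\item[(BS)] Let \(H_0\) and \(H\) be Hermitian metrics with the same determinant on a holomorphic bundle over the unit ball of \(\CC^2\), and suppose that \(H\) satisfies this equation. Then each \(H_0\)-covariant derivative of \(\log(H_0^{-1}H)\) is bounded on the half ball in terms of \(\sup|\log(H_0^{-1}H)|\) and bounds on the curvature of \(H_0\) and its covariant derivatives \cite[Proposition~1]{BS94}, \cite[Theorem~C.1]{JW18}.
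\end{enumerate}

\begin{proposition}\label{pro-existence}
For each \((\mu,S)\in\mathcal U\) there is a unique \(\xi_{\mu,S}\in\Os^{3/4}\) such that
\[
\widehat M_{\mu,S}=e^{i\xi_{\mu,S}}\cdot M_{\mu,S}
\]
is a monopole. The sections \(\xi_{\mu,S}\) are bounded in \(\Os^{3/4}\) and depend continuously on \((\mu,S)\) in \(C^\infty_{\mathrm{loc}}\). Moreover, \(\sigma_\mu(\widehat M_{\mu,S})=S\). In particular, \(\sigma_\mu\colon\M_\mc\to\W_\kappa\) is bijective.
\end{proposition}
\begin{proof}
Write \(M=M_{\mu,S}\). By Lemma~\ref{lem-approximate}(a), the curvature of \(M\) on \(\RR^4\) is bounded in \(\Os^2\), and \(|\Bog_3(M)|\leq C\rho^{-3}\). Here and below, constants are uniform on \(\mathcal U\).

Apply (D) on \(\overline{\BB(0,\lambda)}\times S^1\), with \(x_0\) periodic and with the given metric of \(E\) as boundary value. By uniqueness, the solution \(H\) is independent of \(x_0\).

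We check that \(H\) respects the structure group. Let \(\g^\perp\) be the complement of \(\g\) in \(\fu(V)\) for the trace form. Mostow's decomposition \cite{Mos55} says that \((\xi,\eta)\mapsto e^{i\xi}e^{2i\eta}e^{i\xi}\) is a diffeomorphism from \(\g\times\g^\perp\) onto the positive Hermitian endomorphisms of \(V\). It is \(G\)-equivariant. Thus \(H\) determines sections \(\xi\) and \(\eta\) which vanish on the boundary and satisfy \(\Bog_3(e^{i\eta}e^{i\xi}\cdot M)=0\). Inequality \eqref{eq-kato} for the group \(\mathrm U(V)\) gives
\[
|\eta|\Delta|\eta|\geq\langle\Bog_3(e^{i\xi}\cdot M),\eta\rangle=0\,,
\]
so \(\eta=0\).

We have found a section \(\xi\) of \(\Ad(P)\) over \(\BB(0,\lambda)\), zero on the boundary, with \(\Bog(e^{i\xi}\cdot M)=0\). By \eqref{eq-kato}, \(\Delta|\xi|\geq-C\rho^{-3}\) where \(\xi\neq0\). For \(0<\beta<1\) we have
\[
\Delta\rho^{-\beta}=-\beta\bigl(3+(1-\beta)r^2\bigr)\rho^{-\beta-4}\leq-\beta(1-\beta)\rho^{-3}\,.
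\]
The maximum principle therefore gives \(|\xi|\leq C\rho^{-7/8}\), independently of \(\lambda\).

Next apply (BS), after rescaling, on the four-dimensional ball of radius \(\rho(x)/2\) centred over \(x\). This gives \(\rho^j|\nabla_M^j\xi|\leq C_j\) at \(x\) as soon as \(\lambda>2\rho(x)\). Along a sequence \(\lambda\to\infty\) we obtain a smooth solution \(\xi\) on \(\RR^3\) with the same bounds. Interpolating on these balls between the bound on \(|\xi|\) and the bound on a derivative of sufficiently high order, we get \(\rho^j|\nabla_M^j\xi|\leq C_j\rho^{-3/4}\) for every \(j\). By Lemma~\ref{lem-approximate}(a), we may replace \(\nabla_M\) with \(\nabla\). So \(\xi\) is bounded in \(\Os^{3/4}\).

Since \(\Os^{3/4}\subset\Hs^{s,2}_0\), the pair \(e^{i\xi}\cdot M\) lies in \(\Conf^s\). It has the same scattering matrix as \(M\), namely \(S\). If \(\xi'\) is another solution tending to zero, then \(e^{i\xi'}e^{-i\xi}\) is unitary by Lemma~\ref{lem-kato}, and \(\xi'=\xi\) by uniqueness of the polar decomposition. Continuity in \((\mu,S)\) follows from this uniqueness, the uniform bounds and the Arzelà--Ascoli theorem.
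\end{proof}

\section{Geometry of the moduli space}\label{sec-geometry}

We now differentiate the construction of the previous section. Until Subsection~\ref{subsec-main} we assume that all \(k_j\geq0\).

\subsection{The complex structure}

For \((\mu,S)\in\mathcal U\) and \(\dot S\in T_S\W_\kappa\), let \(\dot M_{\mu,S}\) be the derivative of \(M_{\mu,S}\) in the direction \(\dot S\), and put
\begin{equation}\label{eq-v}
v=\Ad(e^{i\xi_{\mu,S}})\,\dot M_{\mu,S}\in\Hs^{s,1}\,,
\end{equation}
where \(\Ad\) acts on the two complex components.

\begin{proposition}\label{pro-holomorphic}
The map \(\sigma_\mu\colon(\M_\mc,I)\to\W_\kappa\) is biholomorphic. With \(\widehat M=\widehat M_{\mu,S}\), the vector \(\dd\sigma_\mu^{-1}(\dot S)\) is the element \(v^H\in\ker\Dir_{\widehat M}\) in an \(L^2\)-orthogonal decomposition
\begin{equation}\label{eq-hodge}
v=v^H+\dd_{\widehat M}\zeta_1+I\dd_{\widehat M}\zeta_2\,,\qquad\zeta_1,\zeta_2\in\Hs^{s,2}_0\,.
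\end{equation}
\end{proposition}
\begin{proof}
Consider the smooth map
\[
(S',\eta)\mapsto\Bog_3\bigl(e^{i\eta}e^{i\xi_{\mu,S}}\cdot M_{\mu,S'}\bigr)\in\Hs^{s,0}_0\,,
\]
defined for \(S'\) near \(S\) and \(\eta\in\Hs^{s,2}_0\). It vanishes at \((S,0)\). By \eqref{eq-variation}, its derivative in \(\eta\) at that point is the isomorphism \(\dd_{\widehat M}^*\dd_{\widehat M}\). The implicit function theorem gives a smooth family of zeros \(\eta(S')\). The corresponding pairs are integrable, hence are monopoles. Their scattering matrices are \(S'\), since \(\eta(S')\) tends to zero at infinity by \eqref{eq-sobolev}. So \(\sigma_\mu^{-1}\) is smooth.

By \eqref{eq-variation}, the derivative of this family of monopoles in the direction \(\dot S\) is \(v-I\dd_{\widehat M}\zeta_2\), with \(\zeta_2=\dd\eta(\dot S)\). Subtracting its component along the gauge orbit gives \eqref{eq-hodge}. The space \(\ker\Dir_{\widehat M}\) is \(I\)-invariant and orthogonal to the image of \(\dd_{\widehat M}\), so \(v^H\) is orthogonal to the other two terms. These are orthogonal to each other because
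\[
\dd_{\widehat M}^*I\dd_{\widehat M}\zeta=[\Bog_3(\widehat M),\zeta]=0\,.
\]

The map \(\dot S\mapsto v\) is complex linear by Lemma~\ref{lem-approximate}(b), and so is the orthogonal projection \(v\mapsto v^H\). Thus \(\sigma_\mu^{-1}\) is a holomorphic bijection between complex manifolds of dimension \(2\sum_jk_j\), and is therefore biholomorphic.
\end{proof}

\subsection{The holomorphic symplectic form}

Dots and primes will denote derivatives along two tangent vectors to \(\W_\kappa\) at \(S=bz^{-i\kappa}n\).

\begin{proposition}\label{pro-symplectic}
The map \(\sigma_\mu\) takes \(\omega_\CC\) to the form
\begin{equation}\label{eq-residue}
\varpi(\dot S,S')=\oint\bigl\langle\Ad(z^{-i\kappa})(\dot nn^{-1}),\,b^{-1}b'\bigr\rangle\,\dd z\,,
\end{equation}
where the integral is taken anticlockwise over a large circle.
\end{proposition}
\begin{proof}
Let \(v\) and \(v'\) be the vectors \eqref{eq-v}. They are tangent to families of integrable pairs, so they satisfy \(\D_1v_2=\D_2v_1\) for the operators of \(\widehat M\). The same is true of \(v^H\) and \(v'^H\). By \eqref{eq-hodge}, \(v-v^H\) has components \(\D_j(\zeta_1+i\zeta_2)\), and similarly for \(v'\). Integration by parts in \eqref{eq-omega} and the invariance of the bilinear form give
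\[
\omega_\CC(v^H,v'^H)=\omega_\CC(v,v')=\omega_\CC(\dot M_{\mu,S},M_{\mu,S}')\,.
\]

Let \(\psi\) be the frame defining \(M_{\mu,S}\), and put \(Y=\psi^{-1}\dot\psi\) and \(Y'=\psi^{-1}\psi'\). In this frame, \(\dot M_{\mu,S}\) has components \(-2\partial_{\bar z}Y\) and \(-\partial_tY\). Hence
\[
\omega_\CC(\dot M_{\mu,S},M_{\mu,S}')=\int_{\RR^3}\dd z\wedge\langle\dd Y\wedge\dd Y'\rangle\,.
\]
Apply Stokes's theorem to the cylinder \(|z|,|t|\leq\lambda\). On its two lids \(Y'\) is a holomorphic function of \(z\), by \eqref{eq-psi}, so they do not contribute. The integral is therefore the limit, as \(\lambda\to\infty\), of
\[
-\oint_{|z|=\lambda}\dd z\int_{-\lambda}^\lambda\langle Y,\partial_tY'\rangle\,\dd t\,.
\]
For \(t\geq0\), both \(Y\) and \(Y'\) lie in the Lie algebra of \(N_-\), which is isotropic. For \(t\leq0\), we have
\[
Y=n^{-1}\dot n+\Ad(n^{-1}z^{i\kappa})Z\,,
\]
where \(Z\) passes from \(b^{-1}\dot b\) at \(t=-\lambda\) to \(0\) at \(t=0\), with \(Z=O(\lambda^{-1})\) and \(\partial_tZ=O(\lambda^{-2})\). The analogous formula holds for \(Y'\). So the inner integral equals
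\[
-\bigl\langle\Ad(z^{-i\kappa})(\dot nn^{-1}),\,b^{-1}b'\bigr\rangle+O(\lambda^{-2})\,,
\]
and \eqref{eq-residue} follows.
\end{proof}

\subsection{Variation of the mass}

Let \(\mathsf g_\mu\) be the metric on \(\W_\kappa\) obtained from the \(L^2\) metric through \(\sigma_\mu\). The spaces \(\Hs^{s,k}\) change when the centraliser of \(\mu\) does, so we compare different masses in \(L^2\).

For a smooth pair \(M\), let \(\Pi_M\) be the orthogonal projection onto the \(L^2\) closure of \(\dd_M(C_c^\infty)\).

\begin{lemma}\label{lem-projection}
If \(M_l\to M\) in \(C^\infty_{\mathrm{loc}}\) and \(v_l\to v\) in \(L^2\), then \(\|\Pi_{M_l}v_l\|_{L^2}\to\|\Pi_Mv\|_{L^2}\).
\end{lemma}
\begin{proof}
The inequalities of Kato and Hardy give \(\|\zeta/r\|_{L^2}\leq2\|\dd_M\zeta\|_{L^2}\) for \(\zeta\in C_c^\infty\), for any pair. So every element of the image of \(\Pi_M\) has the form \(\dd_M\zeta\), with \(\zeta\) satisfying this inequality. Conversely, if \(\zeta/r\) and \(\dd_M\zeta\) are in \(L^2\), then cutting off on large dyadic annuli and mollifying shows that \(\dd_M\zeta\) lies in that image.

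Write \(\Pi_{M_l}v_l=\dd_{M_l}\zeta_l\) in this way. Any subsequence has a further subsequence along which \(\dd_{M_l}\zeta_l\) and \(\zeta_l/r\) converge weakly in \(L^2\), say to \(w\) and \(\zeta/r\). Then \(w=\dd_M\zeta\), so \(w\) is in the image of \(\Pi_M\). For \(\zeta'\in C_c^\infty\), the identity
\[
\langle v_l-\Pi_{M_l}v_l,\dd_{M_l}\zeta'\rangle_{L^2}=0
\]
passes to the limit, so \(w=\Pi_Mv\). Thus \(\Pi_{M_l}v_l\) converges weakly to \(\Pi_Mv\), and
\[
\|\Pi_{M_l}v_l\|_{L^2}^2=\langle\Pi_{M_l}v_l,v_l\rangle_{L^2}\to\langle\Pi_Mv,v\rangle_{L^2}=\|\Pi_Mv\|_{L^2}^2\,.\qedhere
\]
\end{proof}

\begin{proposition}\label{pro-mass}
If \(\mu_l\to\mu\) in \(\ft_\kappa\), then \(\mathsf g_{\mu_l}\to\mathsf g_\mu\) in \(C^\infty_{\mathrm{loc}}(\W_\kappa)\).
\end{proposition}
\begin{proof}
By \eqref{eq-hodge},
\[
\mathsf g_\mu(\dot S,\dot S)=\|v\|_{L^2}^2-\|\Pi_{\widehat M}v\|_{L^2}^2-\|\Pi_{\widehat M}Iv\|_{L^2}^2\,.
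\]
Let \((\mu_l,S_l,\dot S_l)\to(\mu,S,\dot S)\), and use a single neighbourhood \(\mathcal U\) of \((\mu,S)\). By Lemma~\ref{lem-approximate}(a) and Proposition~\ref{pro-existence}, the monopoles \(\widehat M_{\mu_l,S_l}\) and the vectors \(v_l\) of \eqref{eq-v} converge in \(C^\infty_{\mathrm{loc}}\), and \(|v_l|\leq C\rho^{-2}\). By dominated convergence, \(v_l\to v\) in \(L^2\). Lemma~\ref{lem-projection} now shows that \(\mathsf g_\mu(\dot S,\dot S)\) is jointly continuous in \((\mu,S,\dot S)\). Hence \(\mathsf g_{\mu_l}\to\mathsf g_\mu\) locally uniformly.

All these metrics are Ricci-flat and Kähler for the same complex structure. Ricci-flat Kähler metrics on a coordinate ball which are uniformly equivalent to the Euclidean metric have uniformly bounded derivatives of every order on a smaller ball. This is the local estimate of Calabi and Evans--Krylov; see \cite[\S3]{HT20}. The convergence is therefore smooth on compact sets.
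\end{proof}

\subsection{The moduli space}\label{subsec-main}

Combining Lemma~\ref{lem-matrices} with Propositions~\ref{pro-complete}, \ref{pro-scattering}, \ref{pro-existence}, \ref{pro-holomorphic}, \ref{pro-symplectic} and~\ref{pro-mass}, we arrive at the main result.

\begin{theorem}\label{thm-main}
Let \(\mu\in\ft_\kappa\). The moduli space \(\M_\mc\) is non-empty if and only if \(k_j\geq0\) for every \(j\). In that case the following hold.
\begin{enumerate}
\item[(a)] It is a connected, complete hyper-Kähler manifold of dimension \(4\sum_jk_j\).
\item[(b)] The scattering map is an isomorphism of holomorphic symplectic manifolds from \((\M_\mc,I,\omega_\CC)\) to \(\W_\kappa\cong\Rat_\kappa\) with the form \eqref{eq-residue}.
\item[(c)] The resulting metrics \(\mathsf g_\mu\) on \(\Rat_\kappa\) depend continuously on \(\mu\in\ft_\kappa\) in the \(C^\infty_{\mathrm{loc}}\) topology.
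\end{enumerate}
\end{theorem}

Since the \(t\)-axis was arbitrary, part (b) applies to each complex structure in the hyper-Kähler family.

For a dominant mass, the condition \(\mu\in\ft_\kappa\) says that \(i\alpha_j(\kappa)\leq0\) for every simple root with \(\alpha_j(\mu)=0\). This is the constraint which Murray and Singer place on the holomorphic charges \cite[\S4]{MS03}, and it holds whenever those charges vanish and the magnetic ones are non-negative. The first sentence of the theorem thus gives their existence conjecture.

The cone \(\ft_\kappa\) contains the open Weyl chamber. If \(\nu\) lies in that chamber, then \(\mu+\varepsilon\nu\) is regular for \(\varepsilon>0\), and \(\mathsf g_{\mu+\varepsilon\nu}\to\mathsf g_\mu\) as \(\varepsilon\to0\). This is the conjecture of Lee, Weinberg and Yi as stated in \cite[\S3]{MS03}. Part (c) cannot be extended to any other point of the closed chamber, since there the dimension formula of \cite{Men24} gives a strictly smaller number.

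For example, take \(G=\mathrm{SU}(3)\) with its standard positive roots, and
\[
i\mu_\varepsilon=\operatorname{diag}(1+\varepsilon,1-\varepsilon,-2)\,,\qquad i\kappa=\operatorname{diag}(k_1,k_2-k_1,-k_2)\,.
\]
At \(\varepsilon=0\) the unbroken group is \(\mathrm U(2)\), and after conjugating within it we may assume that \(2k_1\leq k_2\). The moduli space is then non-empty exactly when \(k_1\geq0\). The case \((k_1,k_2)=(1,2)\) is the twelve-dimensional one studied by Dancer \cite{Dan93} through Nahm's equations. For all \(0\leq2k_1\leq k_2\), the \(L^2\) metric of mass \(\mu_0\) is complete, and it is the smooth limit of the metrics of mass \(\mu_\varepsilon\) on a fixed holomorphic symplectic manifold.

\begin{thebibliography}{FKMM99}

\bibitem[AH88]{AH88} Atiyah, M. F. and Hitchin, N. J. \emph{The geometry and dynamics of magnetic monopoles}. Princeton University Press, 1988.

\bibitem[Ban93]{Ban93} Bando, S. Einstein--Hermitian metrics on non-compact Kähler manifolds. In: \emph{Einstein metrics and Yang--Mills connections}. Dekker, 1993.

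\bibitem[BS94]{BS94} Bando, S. and Siu, Y.-T. Stable sheaves and Einstein--Hermitian metrics. In: \emph{Geometry and analysis on complex manifolds}. World Scientific, 1994, 39--50.

\bibitem[BFN19]{BFN19} Braverman, A., Finkelberg, M. and Nakajima, H. Coulomb branches of \(3d\) \(\mathcal N=4\) quiver gauge theories and slices in the affine Grassmannian. \emph{Adv. Theor. Math. Phys.} 23 (2019), 75--166.

\bibitem[BDG17]{BDG17} Bullimore, M., Dimofte, T. and Gaiotto, D. The Coulomb branch of \(3d\) \(\mathcal N=4\) theories. \emph{Comm. Math. Phys.} 354 (2017), 671--751.

\bibitem[CN22]{CN22} Charbonneau, B. and Nagy, Á. On the construction of monopoles with arbitrary symmetry breaking. arXiv:2205.15246.

\bibitem[CS25]{CS25} Cherkis, S. A. and Stern, M. The asymptotic structure of monopoles in \(\RR^3\), calorons, and ALF instantons. arXiv:2510.15834.

\bibitem[Dan93]{Dan93} Dancer, A. S. Nahm's equations and hyperkähler geometry. \emph{Comm. Math. Phys.} 158 (1993), 545--568.

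\bibitem[Don84]{Don84} Donaldson, S. K. Nahm's equations and the classification of monopoles. \emph{Comm. Math. Phys.} 96 (1984), 387--407.

\bibitem[Don92]{Don92} Donaldson, S. K. Boundary value problems for Yang--Mills fields. \emph{J. Geom. Phys.} 8 (1992), 89--122.

\bibitem[DK90]{DK90} Donaldson, S. K. and Kronheimer, P. B. \emph{The geometry of four-manifolds}. Oxford University Press, 1990.

\bibitem[FKMM99]{FKMM99} Finkelberg, M., Kuznetsov, A., Markarian, N. and Mirković, I. A note on a symplectic structure on the space of \(G\)-monopoles. \emph{Comm. Math. Phys.} 201 (1999), 411--421.

\bibitem[GRG97]{GRG97} Gibbons, G. W., Rychenkova, P. and Goto, R. HyperKähler quotient construction of BPS monopole moduli spaces. \emph{Comm. Math. Phys.} 186 (1997). arXiv:hep-th/9608085.

\bibitem[HT20]{HT20} Hein, H.-J. and Tosatti, V. Higher-order estimates for collapsing Calabi--Yau metrics. \emph{Camb. J. Math.} 8 (2020), 683--773.

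\bibitem[Hur85]{Hur85} Hurtubise, J. Monopoles and rational maps: a note on a theorem of Donaldson. \emph{Comm. Math. Phys.} 100 (1985), 191--196.

\bibitem[Hur89]{Hur89} Hurtubise, J. The classification of monopoles for the classical groups. \emph{Comm. Math. Phys.} 120 (1989), 613--641.

\bibitem[JW18]{JW18} Jacob, A. and Walpuski, T. Hermitian Yang--Mills metrics on reflexive sheaves over asymptotically cylindrical Kähler manifolds. \emph{Comm. Partial Differential Equations} 43 (2018), 1566--1598.

\bibitem[Jar98a]{Jar98a} Jarvis, S. Euclidean monopoles and rational maps. \emph{Proc. London Math. Soc.} 77 (1998), 170--192.

\bibitem[Jar98b]{Jar98b} Jarvis, S. Construction of Euclidean monopoles. \emph{Proc. London Math. Soc.} 77 (1998), 193--214.

\bibitem[Kot15]{Kot15} Kottke, C. A Callias-type index theorem with degenerate potentials. \emph{Comm. Partial Differential Equations} 40 (2015), 219--264.

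\bibitem[LWY96]{LWY96} Lee, K., Weinberg, E. J. and Yi, P. Massive and massless monopoles with non-Abelian magnetic charges. \emph{Phys. Rev. D} 54 (1996), 6351--6371.

\bibitem[Men24]{Men24} Mendizabal, J. A hyper-Kähler metric on the moduli spaces of monopoles with arbitrary symmetry breaking. \emph{Ann. Global Anal. Geom.} 66 (2024), 4. arXiv:2306.03069.

\bibitem[Mos55]{Mos55} Mostow, G. D. Some new decomposition theorems for semi-simple groups. \emph{Mem. Amer. Math. Soc.} 14 (1955), 31--54.

\bibitem[MS03]{MS03} Murray, M. K. and Singer, M. A. A note on monopole moduli spaces. \emph{J. Math. Phys.} 44 (2003), 3517--3531.

\bibitem[Nak93]{Nak93} Nakajima, H. Monopoles and Nahm's equations. In: \emph{Einstein metrics and Yang--Mills connections}. Dekker, 1993.

\bibitem[NR01]{NR01} Ni, L. and Ren, H. Hermitian--Einstein metrics for vector bundles on complete Kähler manifolds. \emph{Trans. Amer. Math. Soc.} 353 (2001), 441--456.

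\bibitem[San19]{San19} Sánchez Galán, R. \emph{Monopoles in \(\RR^3\)}. PhD thesis, University College London, 2019.

\bibitem[Tau85]{Tau85} Taubes, C. H. Min-max theory for the Yang--Mills--Higgs equations. \emph{Comm. Math. Phys.} 97 (1985), 473--540.

\bibitem[Tho98]{Tho98} Thomsen, J. F. Irreducibility of \(\overline M_{0,n}(G/P,\beta)\). \emph{Internat. J. Math.} 9 (1998), 367--376.

\end{thebibliography}

\end{document}
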